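\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Relaxation of asymmetric exclusion processes]{Relaxation time of order $N^{3/2}$ for asymmetric exclusion processes on a ring with finite-range jumps and rough symmetric rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider exclusion processes on a ring of $N$ sites whose jump rates have finite range and non-zero mean. Reversible exchanges with bounded rates may be added, and these rates may depend arbitrarily on the position and on the configuration. At densities away from $0$ and $1$, we prove that the $L^2$ relaxation time is of order $N^{3/2}$. This is the Kardar--Parisi--Zhang exponent, for a class in which neither integrability nor attractiveness is assumed. We also show that the worst-case mixing time lies between $cN^{3/2}$ and $CN^{5/3}\log N$. The proof adapts a method for enhanced dissipation with nonlinear diffusion. A bounded correction, built from the totally asymmetric process, is added to the full energy, and every error it creates is absorbed by the full Dirichlet form. The same construction applied to the entropy gives the mixing bound.
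\end{abstract}
\maketitle

\section{Introduction}

A lattice gas with a conserved density approaches equilibrium slowly, because long-wavelength fluctuations must be transported before they can disappear. Without a driving field this transport is diffusive, and a ring of $N$ sites relaxes in a time of order $N^2$. Van Beijeren, Kutner and Spohn \cite{BKS} and Kardar, Parisi and Zhang \cite{KPZ} predicted that a drift lowers the exponent from $2$ to $\frac32$, independently of the microscopic details. Exclusion processes are the standard test of this prediction.

For the symmetric process on the ring, Lacoin \cite{Lacoin} proved cutoff at a time of order $N^2\log N$. The usual bounds for asymmetric processes use only the symmetric part of the generator. This is the case for the method of Fill \cite{Fill} and for the logarithmic Sobolev inequality \cite{LY,Yau97}. The latter gives $O(N^2)$ for the relaxation time and $O(N^2\log N)$ for the mixing time. Such bounds cannot detect the drift.

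The exponent $\frac32$ has been found on the ring through exact solvability. Gwa and Spohn \cite{GS} obtained a spectral gap of order $N^{-3/2}$ for the totally asymmetric simple exclusion process (TASEP) by a Bethe ansatz computation. Kim \cite{Kim} extended this computation to partially asymmetric nearest-neighbor jumps. Baik and Liu \cite{BL} determined the height fluctuations of TASEP on the time scale $N^{3/2}$. The work closest to ours is that of Schmid and Sly \cite{SS}. They proved that TASEP with $k$ particles has mixing time of order $N^2\min(k,N-k)^{-1/2}$. Their proof uses last passage percolation, which is not available once backward or longer jumps are allowed.

More is known on the infinite line. Bal\'azs and Sepp\"al\"ainen \cite{BS} found the order of the current fluctuations for nearest-neighbor jumps. Quastel and Valk\'o \cite{QV} transferred superdiffusivity from TASEP to finite-range jumps, using a resolvent comparison of Sethuraman \cite{Seth}. Quastel and Sarkar \cite{QS} compared transition probabilities with those of TASEP through Dirichlet forms. These results concern particular observables. A bound on the relaxation time must cover all observables at once.

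The acceleration of relaxation by a drift is called enhanced dissipation in fluid mechanics. Wang \cite{Wang} recently established it near Couette flow for a chemotaxis model with density-dependent diffusion. In that work the energy of the full density is kept, together with its whole dissipation, and a bounded Fourier correction adapted to the shear is added. The correction is divided by an upper bound for the diffusion coefficient. The error it produces is then absorbed without any regularity of that coefficient.

This suggests an approach to the following problem: {\bf does every finite-range exclusion process with a drift relax on the scale $N^{3/2}$, even when its symmetric rates are changed in an arbitrary bounded way?} We answer it affirmatively for the $L^2$ relaxation time.

Let $\Omega$ be the set of $\eta\in\{0,1\}^{\Z/N\Z}$ with $k$ particles, and let $\pi$ be the uniform measure on $\Omega$. Put $\rho=k/N$. We write $\eta^{x,y}$ for $\eta$ with the values at $x$ and $y$ exchanged. Fix $R\ge1$ and $\Lambda\ge0$, and consider
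\begin{equation}\label{eq:L}
\begin{aligned}
Lu(\eta)={}&\sum_x\sum_{0<|z|\le R}p(z)\,\eta_x(1-\eta_{x+z})\bigl[u(\eta^{x,x+z})-u(\eta)\bigr]\\
&+\sum_x\sum_{z=1}^R\gamma_{x,z}(\eta)\bigl[u(\eta^{x,x+z})-u(\eta)\bigr].
\end{aligned}
\end{equation}
Here $p\ge0$, the support of $p$ generates the group $\Z$, and
\begin{equation}\label{eq:assumptions}
b:=\sum_z z\,p(z)\ne0,\qquad
0\le\gamma_{x,z}(\eta)=\gamma_{x,z}(\eta^{x,x+z})\le\Lambda.
\end{equation}
No other condition is placed on $\gamma$. The class therefore contains disordered and non-gradient dynamics. The measure $\pi$ is invariant. TASEP is the case $p=\mathbf 1_{\{1\}}$, $\gamma=0$, and we denote its generator by $L_0$.

Let $\|\cdot\|_0$ be the operator norm on the mean-zero functions in $L^2(\pi)$. The relaxation and mixing times are
\begin{align*}
\trel(L)&=\inf\bigl\{t\ge0:\|e^{tL}\|_0\le\tfrac12\bigr\},\\
\tmix(L)&=\inf\bigl\{t\ge0:\max_\eta\|e^{tL}(\eta,\cdot)-\pi\|_{\mathrm{TV}}\le\tfrac14\bigr\}.
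\end{align*}
For a reversible chain, $\trel$ is $\log2$ divided by the spectral gap. In general, submultiplicativity gives
\begin{equation}\label{eq:submult}
\|e^{tL}\|_0\le2^{1-t/\trel(L)}.
\end{equation}

We use two known facts that depend on the solvability of TASEP. Part (i) is a special case of the main theorem of \cite{SS}. Part (ii) is due to Derrida, Evans and Mukamel \cite{DEM}; see also \cite{DL}.

\begin{proposition}[Known results for TASEP]\label{prop:known}
\leavevmode
\begin{enumerate}
\item[(i)] For each $\rho_0\in(0,\frac12]$ there is $C$ such that $\tmix(L_0)\le CN^{3/2}$ for all large $N$ and all $\rho\in[\rho_0,1-\rho_0]$.
\item[(ii)] Let $Y_t$ be the total number of jumps up to time $t$ of the stationary TASEP with $m$ particles, $1\le m<N$. Then
\[
\sigma^2:=\lim_{t\to\infty}\frac{\operatorname{Var}Y_t}{t}
=\frac{N^2}{2N-2}\binom{2N-2}{2m-1}\binom Nm^{-2}.
\]
\end{enumerate}
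\end{proposition}

Our main result identifies the order of the relaxation time.

\begin{theorem}\label{thm:rel}
Fix $p$, $R$, $\Lambda$ as above and $\rho_0\in(0,\frac12]$. There are $c,C,N_0>0$, depending only on these data, such that
\[
cN^{3/2}\le\trel(L)\le CN^{3/2}
\]
for all $N\ge N_0$, all $\rho\in[\rho_0,1-\rho_0]$ and all $\gamma$ satisfying \eqref{eq:assumptions}. In particular, every non-zero eigenvalue of $L$ has real part at most $-cN^{-3/2}$.
\end{theorem}

The second result concerns total variation. For a probability density $f$ with respect to $\pi$, put $H(f)=\int f\log f\,d\pi$.

\begin{theorem}\label{thm:mix}
Under the assumptions of Theorem \ref{thm:rel},
\[
cN^{3/2}\le\tmix(L)\le CN^{5/3}\log N.
\]
If the initial law has density $f$, then the law at time $t$ is within $\frac14$ of $\pi$ in total variation for all $t\ge C(1+H(f))N^{3/2}$.
\end{theorem}

\begin{remark}
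Theorem \ref{thm:rel} is sharp, but the worst-case upper bound in Theorem \ref{thm:mix} is not expected to be. The predicted order of $\tmix$ is $N^{3/2}$, and we do not reach it. We also do not show that an eigenvalue with real part of order $N^{-3/2}$ exists. Since $L$ need not be normal, this does not follow from the lower bound on $\trel$. To our knowledge, the upper bounds above are the first with exponent below $2$ for general finite-range jumps, and the first for general rates $\gamma$.
\end{remark}

\begin{remark}
Lemma \ref{lem:forms} and Proposition \ref{prop:energy} do not depend on $k$. They show that $\trel(L)$ and $\trel(L_0)$ are comparable for every particle number. The condition $b\ne0$ cannot be dropped. If $b=0$, the same argument compares $L$ with the symmetric process and gives a relaxation time of order $N^2$.
\end{remark}

The table summarizes the bounds at a fixed density.
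\begin{center}
\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lccl}
\toprule
Process & $\trel$ & $\tmix$ & Source\\
\midrule
Symmetric & $\asymp N^2$ & $\asymp N^2\log N$ & \cite{Lacoin}\\
TASEP & $O(N^{3/2})$ & $\asymp N^{3/2}$ & \cite{SS}\\
Class \eqref{eq:L} & $O(N^2)$ & $O(N^2\log N)$ & \cite{LY,Yau97}\\
Class \eqref{eq:L} & $\asymp N^{3/2}$ & $O(N^{5/3}\log N)$ & Theorems \ref{thm:rel}, \ref{thm:mix}\\
\bottomrule
\end{tabular}
\end{center}

\noindent\textbf{Notation.}
\begin{itemize}
\item After reflecting the ring if necessary, we assume $b>0$. The integer $N$ is always large. Constants $c,C>0$ may vary and depend only on $p,R,\Lambda,\rho_0$.
\item $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\pi)$, and $\osc=\max-\min$.
\item An \emph{edge} $e=(e^-,e^+)$ is a transition of TASEP in $\Omega$. We put $\nabla_eu=u(e^+)-u(e^-)$ and
\[
\Gamma(u)(\eta)=\sum_{e:\,e^-=\eta}(\nabla_eu)^2,\qquad
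D(u)=-\langle u,L_0u\rangle=\frac1{2|\Omega|}\sum_e(\nabla_eu)^2.
\]
\item We set $T=N^{5/3}$, $\ell=\lfloor N^{5/6}\rfloor$ and $n=\lfloor N/\ell\rfloor\asymp N^{1/6}$. The ring is divided into intervals $I_1,\dots,I_n$ with lengths in $[\ell,2\ell]$. With $S_i=\sum_{x\in I_i}\eta_x$, define
\[
\Phi(\eta)=\sum_{i=1}^n\frac{(S_i-\rho|I_i|)^2}{|I_i|}\in[0,N].
\]
\end{itemize}

\noindent\textbf{Organization of the paper.}
Section \ref{sec:ideas} describes the two corrected functionals. Section \ref{sec:prelim} contains the bounds on the generator and the estimates for TASEP. The functionals are shown to be monotone in Section \ref{sec:energy}, and both theorems are proved in Section \ref{sec:proofs}.

\section{Main ideas and corrected functionals}\label{sec:ideas}

Write $L=bL_0+V$. In the analogy with \cite{Wang}, TASEP plays the part of the shear flow with constant diffusion, and $V$ plays the part of the nonlinear diffusion. The operator $V$ is neither small nor regular.

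\subsection{The corrected energy}
For $u_t=e^{tL}u$, the derivative of $\|u_t\|^2$ is comparable to $-D(u_t)$. Used alone, this gives only the diffusive rate. No Fourier multiplier diagonalizes TASEP, so we build the correction from its semigroup:
\begin{equation}\label{eq:E}
E(t)=\|u_t\|^2+\delta\,\|u_t-e^{tbL_0}u\|^2.
\end{equation}
The second term is at most $4\delta\|u\|^2$.

\noindent\textbf{Key observation 1: the full dissipation pays for the correction.}
The operator $V$ is a sum of local pieces, each of which preserves $\pi$. Its bilinear form is therefore bounded by $D$. This is the mechanism behind the sector condition in \cite{Var}. If $\delta$ is small compared with the size of the rates, then $E$ is non-increasing. Once TASEP has relaxed, the correction forces $\|u_t\|$ to have lost a fixed fraction of its value. Related comparisons appear in \cite{Seth,QV,QS} and, for damped waves, in \cite{Haraux}. The argument is symmetric in the two processes, so it also transfers lower bounds.

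\subsection{The corrected entropy}
A deterministic initial state has entropy of order $N$, so Theorem \ref{thm:rel} alone gives a poor mixing bound. Diffusion removes the entropy inside the blocks $I_i$ in a time of order $\ell^2$. Up to an error of order $n\log N$, what remains is bounded by the mean of $\Phi$.

\noindent\textbf{Key observation 2: exponential moments for TASEP control means for $L$.}
Let $f_t$ be the density of the process generated by $L$. For a small $\theta>0$, put $T_1=2T/b$ and
\begin{equation}\label{eq:F}
\psi_\tau=\log\bigl(e^{(T_1-\tau)bL_0}e^{\theta\Phi}\bigr),\qquad
F(\tau)=H(f_{t+\tau})+\delta\langle\psi_\tau,f_{t+\tau}\rangle,\qquad 0\le\tau\le T_1.
\end{equation}
The correction $\psi_\tau$ has bounded increments. The error produced by $V$ is again absorbed, now by the entropy production, in the spirit of the relative entropy method \cite{Yau91}. This brings the entropy down to $O(N^{1/6}\log N)$ by time $O(N^{5/3}\log N)$. Theorem \ref{thm:rel} then finishes the proof.

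\section{Preliminary estimates}\label{sec:prelim}

\subsection{Bounds on the generator}
\begin{lemma}\label{lem:forms}
The measure $\pi$ is invariant for $L$. There are $\kappa,K>0$, independent of $N$ and $k$, such that
\begin{equation}\label{eq:forms}
-\langle u,Lu\rangle\ge\kappa D(u),\qquad
|\langle Vu,w\rangle|\le K D(u)^{1/2}D(w)^{1/2}.
\end{equation}
If $f\ge0$ and $|\nabla_e\psi|\le1$ for all $e$, then
\begin{equation}\label{eq:form-entropy}
|\langle V\psi,f\rangle|\le K D(\sqrt f)^{1/2}\langle\Gamma(\psi),f\rangle^{1/2}+KD(\sqrt f).
\end{equation}
\end{lemma}

\begin{proof}
For $1\le z\le R$, let $X_{x,z}u(\eta)=u(\eta^{x,x+z})-u(\eta)$. Let $C_{x,z}$ be the generator of TASEP on the oriented cycle
\[
x\to x+1\to\dots\to x+z\to x.
\]
Summing $C_{x,z}$ over $x$ gives $zL_0$ plus the generator of jumps by $-z$. The generators of jumps by $z$ and by $-z$ add up to $\sum_xX_{x,z}$. Hence $V=\sum_xV_x$, where
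\[
V_x=\sum_{z=1}^R\bigl[p(z)(X_{x,z}-C_{x,z})+p(-z)C_{x,z}+\gamma_{x,z}X_{x,z}\bigr].
\]

For each $x$, divide $\Omega$ into classes $\mathcal C$ of configurations that agree outside $\{x,\dots,x+R\}$. A class has at most $2^{R+1}$ elements and is connected by its edges, regarded as unoriented. On each class, $V_x$ is a matrix with bounded entries and zero row sums. Its column sums vanish as well. Indeed, $X_{x,z}$ and $\gamma_{x,z}X_{x,z}$ are symmetric, and a cycle carries as many pairs $10$ as pairs $01$. Since $L_0$ preserves $\pi$, so does $L$. Subtracting constants from $u$ and $w$, we obtain
\begin{equation}\label{eq:class}
\Bigl|\sum_{\eta\in\mathcal C}w\,V_xu\Bigr|\le C\osc_{\mathcal C}u\,\osc_{\mathcal C}w,\qquad
\osc_{\mathcal C}u\le\sum_{e\subset\mathcal C}|\nabla_eu|.
\end{equation}
As $x$ varies, each edge lies in at most $R$ classes. Summation and the Cauchy--Schwarz inequality give the second bound in \eqref{eq:forms}.

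For every edge $e\subset\mathcal C$,
\[
\osc_{\mathcal C}f\le2\osc_{\mathcal C}\sqrt f\,\Bigl(\sqrt{f(e^-)}+\osc_{\mathcal C}\sqrt f\Bigr).
\]
Thus \eqref{eq:class} and $|\nabla_e\psi|\le1$ imply
\[
\Bigl|\sum_{\eta\in\mathcal C}f\,V_x\psi\Bigr|
\le C\osc_{\mathcal C}\sqrt f\sum_{e\subset\mathcal C}\sqrt{f(e^-)}\,|\nabla_e\psi|
+C\bigl(\osc_{\mathcal C}\sqrt f\bigr)^2.
\]
The same summation yields \eqref{eq:form-entropy}.

Finally, invariance of $\pi$ gives
\[
-\langle u,Lu\rangle\ge\frac14\sum_{x,z}p(z)\int\bigl[u(\eta^{x,x+z})-u(\eta)\bigr]^2d\pi.
\]
The support of $p$ generates $\Z$. The transposition of $x$ and $x+1$ is therefore a product of a bounded number of transpositions $(y,y+z)$ with $p(z)>0$ and $|y-x|\le C$. Each of them preserves $\pi$. Telescoping proves the first bound in \eqref{eq:forms}.
\end{proof}

\subsection{Relaxation, mixing and entropy}
The first lemma is standard.

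\begin{lemma}\label{lem:standard}
For any irreducible generator with invariant measure $\pi$, we have $\trel\le4\tmix$. If the initial density is $f$ and $t\ge9(1+H(f))\trel$, then the law at time $t$ is within $\frac14$ of $\pi$ in total variation.
\end{lemma}

\begin{proof}
At $t=4\tmix$ the worst-case distance is at most $\frac1{16}$. The operator $u\mapsto e^{tL}u-\int u\,d\pi$ then has norm at most $\frac18$ on $L^\infty$ and at most $2$ on $L^1$. By interpolation, its norm on $L^2$ is at most $\frac12$.

Next put $a=8(1+H(f))$ and $f_1=f\mathbf 1_{\{f\le e^a\}}$. Since $\int f\log_+f\,d\pi\le H(f)+1$, the function $f-f_1$ has mass at most $\frac18$. Also $\|f_1\|\le e^{a/2}$. By \eqref{eq:submult}, the distance at time $t$ is at most $\frac18+2^{-t/\trel}e^{a/2}\le\frac14$.
\end{proof}

We next use the logarithmic Sobolev inequality for symmetric exclusion \cite{LY,Yau97}. It states that, for the uniform measure on configurations of a segment of $m$ sites with any fixed particle number,
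\[
\operatorname{Ent}(f)\le Cm^2\sum_x\E\Bigl[\sqrt{f(\eta^{x,x+1})}-\sqrt{f(\eta)}\Bigr]^2.
\]

\begin{lemma}\label{lem:two-scale}
Every probability density $f$ satisfies
\[
H(f)\le C\bigl(\ell^2D(\sqrt f)+n\log N+\langle\Phi,f\rangle\bigr).
\]
\end{lemma}

\begin{proof}
Split $H(f)$ into the relative entropy of the law of $S=(S_1,\dots,S_n)$ and the averaged conditional entropy given $S$. Conditionally on $S$, the measure $\pi$ is a product of uniform measures on the blocks. By tensorization, the conditional part is at most $C\ell^2D(\sqrt f)$.

The other part is at most the mean of $-\log\pi(S=s)$, where $s$ has the law of $S$ under $f\,d\pi$. Since $\pi$ is the Bernoulli$(\rho)$ product measure conditioned on the particle number,
\[
\pi(S=s)\ge\prod_i\binom{|I_i|}{s_i}\rho^{s_i}(1-\rho)^{|I_i|-s_i}
\ge\prod_i\frac1{|I_i|+1}\exp\Bigl(-\frac{(s_i-\rho|I_i|)^2}{\rho(1-\rho)|I_i|}\Bigr).
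\]
The last step uses $\binom ms(s/m)^s(1-s/m)^{m-s}\ge(m+1)^{-1}$ and the bound of relative entropy by the $\chi^2$ distance. Taking logarithms proves the lemma.
\end{proof}

\subsection{Height functions for TASEP}
A \emph{height function} is a map $h:\Z\to\math{R}$ with increments $\eta_x=h(x)-h(x-1)\in\{0,1\}$. Attach independent rate-one Poisson clocks to the sites of the ring. When the clock at $x$ rings, replace
\[
h(y)\quad\text{by}\quad\max\{h(y-1),\,h(y+1)-1\}\qquad\text{for all }y\equiv x\pmod N.
\]
This lowers $h(y)$ by $\eta_y(1-\eta_{y+1})$, so it sorts the pair $(\eta_y,\eta_{y+1})$. If the increments are $N$-periodic, they perform TASEP on the ring. All copies of TASEP below use the same clocks.

The evolution $h\mapsto h_t$ is monotone. It commutes with adding constants and with pointwise suprema. It preserves the sitewise order of increments. On the ring, it does not increase the number of sites at which two configurations differ.

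Let $G_t(y,\cdot)$ be the evolution of $x\mapsto\min(x-y,0)$. Every height function equals $\max_y[h(y)+G_0(y,\cdot)]$. We thus have the variational formula (cf.\ \cite{Sep})
\begin{equation}\label{eq:variational}
h_t(x)=\max_{y\in\Z}\bigl[h(y)+G_t(y,x)\bigr].
\end{equation}
The maximum is attained because all terms lie in $h(0)+\Z$. The increments of $G_t(y,\cdot)$ are non-decreasing in $y$, since this holds at $t=0$.

From now on, a \emph{slope} is a number $r=m/N\in[\rho_0/2,1-\rho_0/2]$ with $m\in\Z$. For a configuration $\xi$ with $m$ particles and height function $h$, let
\[
W(\xi)=\osc_x\bigl(h(x)-rx\bigr)\le N.
\]
Apply the maximal inequality for sampling without replacement \cite{Serfling} on the two halves of the ring. For uniform $\xi$, it gives
\begin{equation}\label{eq:W}
\PP(W(\xi)>a)\le Ce^{-ca^2/N},\qquad \E W(\xi)\le C\sqrt N.
\end{equation}
The stationary jump rate per site is $J(r)=\beta r(1-r)$, where $\beta=\frac N{N-1}\in(1,2]$. Let $h^r_t$ be the evolution of $x\mapsto\lfloor rx\rfloor$, and put
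\[
\Delta_t^r=\max_x|h_t^r(x)-rx+J(r)t|.
\]

\begin{lemma}\label{lem:planes}
For every slope $r$,
\begin{align}
\E\Delta_t^r&\le C\sqrt N&&(0\le t\le N^{3/2}),\label{eq:plane-mean}\\
\PP(\Delta_T^r>a)&\le C\exp(-caN^{-7/12})&&(a\ge0).\label{eq:plane-tail}
\end{align}
\end{lemma}

\begin{proof}
\noindent{\bf Step I. A martingale bound.}
Write $J=J(r)$. Let $\xi_t$ be stationary with $m=rN$ particles, and let $h_t$ be its height function, with $h_0(0)=0$. The number of jumps is $Y_t=\sum_{x=1}^N(h_0(x)-h_t(x))$. Let $\omega(\xi)$ be the number of possible jumps from $\xi$, and let $\chi$ be the mean-zero solution of $-L_0\chi=\omega-NJ$. Then
\[
M_t=Y_t-NJt+\chi(\xi_t)-\chi(\xi_0)
\]
is a martingale with stationary increments. Proposition \ref{prop:known}(ii) and Stirling's formula give $\E M_t^2=\sigma^2t\le CN^{3/2}t$.

For two initial height functions with $m$ particles per period, monotonicity gives $|Y_t-Y'_t|\le N\osc(h_0-h_0')$. Since $\chi(\xi)=\lim_{t\to\infty}(\E_\xi Y_t-NJt)$, it follows that
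\[
|\chi(\xi)|\le N\bigl(W(\xi)+\E W\bigr).
\]
The average of $h_t(x)-rx$ over a period differs from $-Y_t/N$ by at most $W(\xi_0)$. Hence
\[
|h_t(x)-rx+Jt|\le W(\xi_t)+W(\xi_0)+|Y_t-NJt|/N.
\]
Moreover, $|h_t-h_t^r|\le W(\xi_0)+1$ by monotonicity. Combining these bounds, we get
\begin{equation}\label{eq:Delta}
\Delta_t^r\le|M_t|/N+2W(\xi_t)+3W(\xi_0)+2\E W+1.
\end{equation}
Together with \eqref{eq:W}, this proves \eqref{eq:plane-mean}.

\noindent{\bf Step II. Exponential tails.}
Doob's inequality gives $\E\sup_{t\le T}|M_t|/N\le CN^{7/12}$. The total jump rate is at most $N$. By stationarity and \eqref{eq:W},
\[
\PP\Bigl(\sup_{t\le T}W(\xi_t)>N^{7/12}\Bigr)\le C(1+NT)e^{-cN^{1/6}}.
\]
Thus \eqref{eq:Delta} provides $B=CN^{7/12}$ with $\PP(\sup_{t\le T}\Delta_t^r>B)\le\frac14$.

Let $Z_t^\pm=\max_x\pm(h_t^r(x)-rx+Jt)$ and $q_\pm(a)=\PP(\sup_{t\le T}Z_t^\pm>a)$. For $a\ge1$, stop when $Z^\pm$ first exceeds $a$. At that time $\tau$ we have $Z^\pm_\tau\le a+1$. In the two cases, respectively,
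\[
h_\tau^r(x)\le\lfloor rx\rfloor-J\tau+a+2,\qquad
h_\tau^r(x)\ge\lfloor rx\rfloor-J\tau-a-2.
\]
Monotonicity and the strong Markov property give $q_\pm(a+2+B)\le\frac14q_\pm(a)$. Iteration proves \eqref{eq:plane-tail}.
\end{proof}

Put $v=\beta(1-2\rho)$, so that $J(\rho+\lambda)=J(\rho)+v\lambda-\beta\lambda^2$. For given $x,y,t$, we call $s=y-x+vt$ the \emph{offset}. Applying \eqref{eq:variational} to $h^{\rho+\lambda}$ gives, whenever $\rho+\lambda$ is a slope,
\begin{equation}\label{eq:G}
\widetilde G_t(y,x):=G_t(y,x)-\rho(x-y)+J(\rho)t\le-\lambda s+\beta\lambda^2t+\Delta_t^{\rho+\lambda}+1.
\end{equation}

\subsection{Two estimates for TASEP}
We first show that a large-scale profile survives for a time of order $N^{3/2}$.

\begin{lemma}\label{lem:lower}
We have $\trel(L_0)\ge cN^{3/2}$.
\end{lemma}

\begin{proof}
Let $B\ge1$ be a constant to be chosen, and set
\[
\nu=\frac{\lceil B\sqrt N\rceil}N,\qquad t=\frac{N^{3/2}}{B^2},\qquad g(y)=\nu\operatorname{dist}(y,N\Z).
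\]
Let $A$ be the set of $\eta\in\Omega$ whose height function, normalized by $h(0)=0$, satisfies $|h(x)-\rho x-g(x)|\le\sqrt N$ for all $x$. Let $\Delta$ be the largest of $\Delta_t^\rho$ and $\Delta_t^{\rho\pm\nu}$. By \eqref{eq:G},
\begin{equation}\label{eq:G-cone}
\widetilde G_t(y,x)\le-\nu|s|+\beta\nu^2t+\Delta+1.
\end{equation}
Fix $x$. A maximizer $y$ in \eqref{eq:variational} for $h^\rho$ satisfies $\widetilde G_t(y,x)\ge-\Delta$. Its offset therefore obeys $\nu|s|\le\beta\nu^2t+2\Delta+1$.

Now start from $\eta\in A$. In \eqref{eq:variational}, use \eqref{eq:G-cone} for the upper bound and the point $y$ just found for the lower bound. Since $g$ is $\nu$-Lipschitz,
\[
|h_t(x)-\rho x+J(\rho)t-g(x-vt)|\le\sqrt N+\beta\nu^2t+3\Delta+1.
\]
Here $\beta\nu^2t\le8\sqrt N$. By \eqref{eq:plane-mean}, $\Delta\le C_1\sqrt N$ with probability at least $\frac12$, where $C_1$ does not depend on $B$. On this event,
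\[
W(\eta_t)\ge\nu\Bigl(\frac N2-1\Bigr)-2\bigl(9\sqrt N+3\Delta+1\bigr)\ge\Bigl(\frac B2-21-6C_1\Bigr)\sqrt N.
\]
Put $A'=\{W\ge B\sqrt N/4\}$. Fix $B$ so large that the last inequality implies $\eta_t\in A'$ and that $\pi(A')\le\frac14$. Then
\[
\|e^{tL_0}\|_0\ge\langle\mathbf 1_A,e^{tL_0}\mathbf 1_{A'}\rangle-\pi(A)\pi(A')\ge\frac{\pi(A)}4.
\]

Along any sequence with $\rho\to\rho_\infty$, the rescaled function $N^{-1/2}(h(x)-\rho x)$ converges in law to $\sqrt{\rho_\infty(1-\rho_\infty)}$ times a Brownian bridge \cite[Theorem 24.1]{Bill}. The bridge gives positive probability to every uniform neighborhood of a continuous function vanishing at both ends. By compactness in $\rho$, we have $\pi(A)\ge c$ for large $N$. The conclusion now follows from \eqref{eq:submult}.
\end{proof}

The next proof traps TASEP between two stationary copies. The comparison of maximizers comes from last passage percolation \cite{BCS,CP}.

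\begin{lemma}\label{lem:moment}
There is a constant $\theta\in(0,\frac16]$ such that TASEP satisfies
\[
\max_{\eta\in\Omega}\E_\eta\,e^{\theta\Phi(\eta_{2T})}\le e^{Cn}.
\]
\end{lemma}

\begin{proof}
\noindent{\bf Step I. Comparison with stationary copies.}
Let $j$ be an integer with $1\le j\le\rho_0N/4$, and put $\nu=j/N$. Let $\xi_t^\pm$ be stationary with $k\pm2j$ particles. Let $\Delta$ be the largest of the five variables $\Delta_T^r$ with $r\in\{\rho,\rho\pm\nu,\rho\pm2\nu\}$. We claim that $\xi_T^-\le\eta_T\le\xi_T^+$ on the event
\[
\mathcal G=\bigl\{W(\eta)+W(\xi_0^+)+W(\xi_0^-)+2\Delta+1\le\tfrac12\nu^2T\bigr\}.
\]

Consider a configuration $\zeta$ of slope $\rho+\mu$, with height function $h(y)=(\rho+\mu)y+\varphi(y)$. Monotonicity gives
\[
h_T(x)\ge(\rho+\mu)x-J(\rho+\mu)T+\min\varphi-\Delta_T^{\rho+\mu}.
\]
Compare this with \eqref{eq:G} at a maximizer in \eqref{eq:variational}. The offset of that maximizer satisfies
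\[
(\lambda-\mu)s\le\beta(\lambda^2-\mu^2)T+W(\zeta)+\Delta_T^{\rho+\mu}+\Delta_T^{\rho+\lambda}+1.
\]
Take $(\mu,\lambda)=(0,\pm\nu)$ for $\eta$, and $(\mu,\lambda)=\pm(2\nu,\nu)$ for $\xi_0^\pm$. On $\mathcal G$, the corresponding offsets $s$ and $s^\pm$ obey, for every $x$,
\[
|s|\le(\beta+\tfrac12)\nu T,\qquad\pm s^\pm\ge(3\beta-\tfrac12)\nu T.
\]
These two thresholds differ by at least $\nu T\ge1$. A maximizer $y$ for $\eta$ at $x$ and a maximizer $y'$ for $\xi_0^+$ at $x-1$ thus satisfy $y\le y'$. By \eqref{eq:variational},
\[
\eta_T(x)\le G_T(y,x)-G_T(y,x-1)\le G_T(y',x)-G_T(y',x-1)\le\xi_T^+(x).
\]
The inequality $\xi_T^-\le\eta_T$ is proved in the same way.

\noindent{\bf Step II. A tail bound.}
Put $a=j^2/N$, so that $\nu^2T=aN^{2/3}$. Suppose that
\[
a\ge a_0:=4n+8(W(\eta)+1)N^{-2/3}.
\]
Outside $\mathcal G$, either one of $W(\xi_0^\pm)$ exceeds $aN^{2/3}/8$, or $\Delta>aN^{2/3}/16$. By \eqref{eq:W} and \eqref{eq:plane-tail}, $\PP(\mathcal G^c)\le Ce^{-ca}$.

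Define $\Phi^\pm$ from $\xi_T^\pm$ as $\Phi$ is defined from $\eta$, with $\rho\pm2\nu$ in place of $\rho$. On $\mathcal G$, Step I gives
\[
\Phi(\eta_T)\le2\Phi^++2\Phi^-+8a.
\]
The law of $\xi_T^\pm$ is at most $N+1$ times the Bernoulli product measure with the same density. Under that measure, Hoeffding's inequality shows that the exponential of each summand of $\Phi^\pm$ has mean at most $3$. Hence
\[
\PP(\Phi^\pm>a)\le(N+1)3^ne^{-a}\le e^{-a/2}.
\]
We conclude that $\PP(\Phi(\eta_T)>12a)\le Ce^{-ca}$.

Given $a'\in[1,N]$, choose $j=\lfloor\frac{\rho_0}4\sqrt{a'N}\rfloor$. Then $\rho_0^2a'/64\le a\le a'/12$. Since $\Phi\le N$, we obtain $\PP(\Phi(\eta_T)>a')\le Ce^{-ca'}$ for all $a'\ge64a_0/\rho_0^2$. For a sufficiently small constant $\theta\le\frac16$, this implies
\begin{equation}\label{eq:one-window}
\log\E_\eta\,e^{\theta\Phi(\eta_T)}\le C\bigl(n+N^{-2/3}W(\eta)\bigr).
\end{equation}

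\noindent{\bf Step III. Removing the dependence on $\eta$.}
The Cauchy--Schwarz inequality gives $W(\eta)\le2\sqrt{N\Phi(\eta)}+4\ell$. By Young's inequality, the right side of \eqref{eq:one-window} is at most $Cn+\theta N^{-1/3}\Phi(\eta)$. It is also at most $CN^{1/3}$, because $W\le N$. The Markov property and Jensen's inequality now yield
\[
\E_\eta\,e^{\theta\Phi(\eta_{2T})}\le e^{Cn}\bigl(\E_\eta\,e^{\theta\Phi(\eta_T)}\bigr)^{N^{-1/3}}\le e^{Cn+C}.\qedhere
\]
\end{proof}

\section{Corrected energy and entropy estimates}\label{sec:energy}

\subsection{The energy estimate}
We state the estimate for two general generators, because it will be used in both directions.

\begin{proposition}\label{prop:energy}
Let $L$ and $L'$ be irreducible generators with invariant measure $\pi$. Put $\mathcal E(u)=-\langle u,Lu\rangle$ and $\mathcal E'(u)=-\langle u,L'u\rangle$. Suppose that
\[
|\langle(L-L')u,w\rangle|\le K_1\mathcal E(u)^{1/2}\mathcal E'(w)^{1/2}\qquad\text{for all }u,w.
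\]
Then $\trel(L)\le\lceil32/\delta\rceil\,\trel(L')$, where $\delta=\min\{1,4K_1^{-2}\}$.
\end{proposition}

\begin{proof}
Let $u$ have mean zero and norm one. Put $u_t=e^{tL}u$ and $w_t=u_t-e^{tL'}u$, so that
\[
\partial_tw_t=L'w_t+(L-L')u_t.
\]
As in \eqref{eq:E}, let $E(t)=\|u_t\|^2+\delta\|w_t\|^2$. Young's inequality gives
\begin{align*}
\frac{dE}{dt}&\le-2\mathcal E(u_t)-2\delta\mathcal E'(w_t)+2\delta K_1\mathcal E(u_t)^{1/2}\mathcal E'(w_t)^{1/2}\\
&\le-\Bigl(2-\frac{\delta K_1^2}2\Bigr)\mathcal E(u_t)\le0.
\end{align*}
Thus $E(t)\le1$. At $t=\trel(L')$ we have $\|w_t\|\ge\|u_t\|-\frac12$. If $\|u_t\|\ge\frac34$, it follows that $\|u_t\|^2\le1-\frac\delta{16}$. The same bound is trivial if $\|u_t\|<\frac34$. Hence $\|e^{tL}\|_0\le e^{-\delta/32}$. Iterating $\lceil32/\delta\rceil$ times completes the proof.
\end{proof}

\subsection{The entropy estimate}
Let $f_t$ be the density at time $t$ of the process generated by $L$, and write $H(t)=H(f_t)$. The inequality $a\log(a'/a)\le2\sqrt a(\sqrt{a'}-\sqrt a)$ and \eqref{eq:forms} give, for $t>0$,
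\begin{equation}\label{eq:production}
H'(t)=\langle f_t,L\log f_t\rangle\le2\langle\sqrt{f_t},L\sqrt{f_t}\rangle\le-2\kappa D(\sqrt{f_t}).
\end{equation}

\begin{proposition}\label{prop:entropy}
For every initial law and every $t\ge0$,
\[
\langle\Phi,f_{t+T_1}\rangle\le Cn+C\bigl(H(t)-H(t+T_1)\bigr).
\]
\end{proposition}

\begin{proof}
Define $\psi_\tau$ by \eqref{eq:F}, with $\theta$ from Lemma \ref{lem:moment}. Then $\psi_{T_1}=\theta\Phi$ and $\psi_0\le Cn$.

Two coupled copies of TASEP started at the ends of an edge differ in at most two sites at all times. Exchanging two sites changes $\Phi$ by at most $6$. Therefore $|\nabla_e\psi_\tau|\le6\theta\le1$. Since $e^d-1\ge d+d^2/3$ for $|d|\le1$, the identity $\partial_\tau\psi_\tau+be^{-\psi_\tau}L_0e^{\psi_\tau}=0$ implies
\[
\partial_\tau\psi_\tau+bL_0\psi_\tau\le-\frac b3\Gamma(\psi_\tau).
\]
Write $f=f_{t+\tau}$. By \eqref{eq:form-entropy} and Young's inequality,
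\[
\frac d{d\tau}\langle\psi_\tau,f\rangle\le-\frac b3\langle\Gamma(\psi_\tau),f\rangle+\langle V\psi_\tau,f\rangle\le K_2D(\sqrt f),
\qquad K_2=K+\frac{3K^2}{4b}.
\]
Choose $\delta=2\kappa/K_2$ in \eqref{eq:F}. By \eqref{eq:production}, $F$ is non-increasing. The inequality $F(T_1)\le F(0)$ reads
\[
\delta\theta\langle\Phi,f_{t+T_1}\rangle\le H(t)-H(t+T_1)+\delta\langle\psi_0,f_t\rangle.
\]
Since $\psi_0\le Cn$, this proves the proposition.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The relaxation time}
\begin{proof}[Proof of Theorem \ref{thm:rel}]
Lemma \ref{lem:lower}, Lemma \ref{lem:standard} and Proposition \ref{prop:known}(i) give
\[
cN^{3/2}\le\trel(L_0)\le4\tmix(L_0)\le CN^{3/2}.
\]
By Lemma \ref{lem:forms}, both pairs $(L,bL_0)$ and $(bL_0,L)$ satisfy the hypothesis of Proposition \ref{prop:energy} with $K_1=K/\sqrt{\kappa b}$. Hence $\trel(L)$ is comparable to $\trel(bL_0)=\trel(L_0)/b$.

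An eigenfunction with eigenvalue $\lambda\ne0$ has mean zero. Letting $t\to\infty$ in \eqref{eq:submult} gives $\operatorname{Re}\lambda\le-\log2/\trel(L)$.
\end{proof}

\subsection{The mixing time}
\begin{proof}[Proof of Theorem \ref{thm:mix}]
The lower bound and the statement for initial density $f$ follow from Theorem \ref{thm:rel} and Lemma \ref{lem:standard}.

For the upper bound, start from any configuration, so that $H(0)\le N$. Fix $t\ge0$ and put $d=H(t)-H(t+2T_1)$. By \eqref{eq:production}, there is $t'\in[t+T_1,t+2T_1]$ with
\[
D(\sqrt{f_{t'}})\le\frac d{2\kappa T_1}.
\]
Proposition \ref{prop:entropy}, applied at time $t'-T_1$, gives $\langle\Phi,f_{t'}\rangle\le Cn+Cd$. Since $\ell^2\le T=bT_1/2$, Lemma \ref{lem:two-scale} yields a constant $C_2$ such that
\[
H(t+2T_1)\le H(t')\le C_2(d+n\log N).
\]
Rearranging, we obtain
\[
H(t+2T_1)\le\frac{C_2}{1+C_2}\bigl(H(t)+n\log N\bigr).
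\]
After $C\log N$ iterations we reach a time $t_*\le CN^{5/3}\log N$ with
\[
H(t_*)\le Cn\log N\le CN^{1/6}\log N.
\]
Apply Lemma \ref{lem:standard} to $f_{t_*}$ and use Theorem \ref{thm:rel}. This gives
\[
\tmix(L)\le t_*+C\bigl(1+H(t_*)\bigr)N^{3/2}\le CN^{5/3}\log N.\qedhere
\]
\end{proof}

\end{document}
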